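\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{tham}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\res}{res}
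\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Galois distinction of irreducible representations]{On Jacquet's conjecture, Langlands quotients and self-adjoint quiver representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a quadratic extension $E/F$ of $p$-adic fields, we give a necessary and sufficient geometric condition for an arbitrary irreducible smooth representation of $GL_n(E)$ to be distinguished by $GL_n(F)$. We deduce Jacquet's conjecture for every representation of pure type whose multisegment has no conjugate self-dual segment, and for every one attached to an indecomposable rigid module of the preprojective algebra. We also obtain a combinatorial classification on a class that strictly contains the ladder representations, and determine the effect of the Zelevinsky involution on distinction.
\end{abstract}
\maketitle

\section{Introduction}
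Fix a quadratic extension $E/F$ of $p$-adic fields, with Galois involution $\tau$ and quadratic character $\eta$. Write $G_n=GL_n(E)$ and $H_n=GL_n(F)$. A smooth representation of $G_n$ is \emph{distinguished} when it carries a non-zero $H_n$-invariant functional, and \emph{$\eta$-distinguished} when it carries a non-zero $(H_n,\eta\circ\det)$-equivariant one. By \cite{Fli}, an irreducible $\pi$ with either property is isomorphic to $\pi^*:=(\pi^\tau)^\vee$. The converse is known as Jacquet's conjecture. It fails in general, even on a single cuspidal line \cite{GMM}, so the problem is to decide when it holds and for which of the two characters.

The answer is known for discrete series \cite{Kab}, generic representations \cite{Mat1} and unitarizable ones \cite{Mat2}. Gurevich \cite{Gur} settled the case of ladder representations (see \cite{Mat3} for inner forms), and Gurevich, Ma and Mitra \cite{GMM} that of products of mutually unlinked ladders. The distinguished standard modules are also known \cite{Gur,MOY}. These are the widest results of which we are aware. Here we treat all irreducible representations.

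The problem reduces to representations of pure type, that is, supported on one line $\{\nu^i\rho:i\in I\}$. Here $\nu=|\det|_E$, $\rho\cong\rho^*$ is supercuspidal, and $I$ is $\Z$ or $\Z+\frac12$. These representations are the Langlands quotients $L(\fm)$, where $\fm$ is a multiset of segments $[a,b]$ in $I$. We have $L(\fm)\cong L(\fm)^*$ exactly when $\fm$ is \emph{symmetric}, meaning stable under $[a,b]\mapsto[-b,-a]$. Call the segments $[-b,b]$ \emph{centered}. There is a bit $\gamma$, depending only on the line, such that all centered segments are $\eta^\gamma$-distinguished and none is $\eta^{\gamma+1}$-distinguished \cite[Proposition 3.9]{Gur}.

Let $\fm\mapsto\fm^t$ be the Zelevinsky involution, which is computed by the algorithm of \cite{MW}. If $I=\Z$, let $\tilde\fm$ be obtained from $\fm$ by moving each non-zero point of each segment away from the origin by $\frac12$, and replacing $0$ by the two points $\pm\frac12$. If $I=\Z+\frac12$, let $\tilde\fm=\fm$. Put $\fm^\sharp=(\tilde\fm)^t$.

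\begin{tham}[Theorems \ref{centered} and \ref{rigid}]\label{A}
Let $\fm$ be any symmetric multisegment, and $\pi=L(\fm)$.
\begin{enumerate}
\item If $\fm$ has no centered segment, then $\pi$ is $\eta^{\gamma+1}$-distinguished. If some centered segment has odd multiplicity in $\fm$, then it is not.
\item If $\fm^\sharp$ has no centered segment, then $\pi$ is $\eta^{\gamma}$-distinguished. If some centered segment has odd multiplicity in $\fm^\sharp$, then it is not.
\item If the component of Lusztig's nilpotent variety attached to $\fm$ has a dense orbit, which consists of indecomposable modules, then $\pi$ is distinguished or $\eta$-distinguished.
\end{enumerate}
\end{tham}

The negative assertion in (1) is contained in \cite{Gur}. Parts (1) and (2) decide both kinds of distinction whenever no centered segment is repeated in $\fm$ or in $\fm^\sharp$. Ladders are a special case, and we recover the main theorem of \cite{Gur}, with its signs and its exclusivity statement.

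Theorem \ref{A} follows from a criterion valid for every $\fm$. Call $L(\fm)$ \emph{$(+1)$-distinguished} if it is $\eta^\gamma$-distinguished, and \emph{$(-1)$-distinguished} if it is $\eta^{\gamma+1}$-distinguished. Let $U=\bigoplus_{i\in I}U_i$, where $\dim U_i$ is the number of segments of $\fm$ containing $i$. The group $\bG=\prod GL(U_i)$ acts on the space $V$ of endomorphisms of $U$ of degree $-1$. Its orbits $\cO_\fn$ are indexed by multisegments, and $IC_\fn$ denotes the simple perverse sheaf of $\cO_\fn$.

For $\ep=\pm1$, an \emph{$\ep$-form} is a non-degenerate $\ep$-symmetric bilinear form on $U$ that pairs $U_i$ with $U_{-i}$. Given one, let $\bK\subset\bG$ be its isometry group and $V^\ep\subset V$ the space of self-adjoint elements. Let $\Lambda^\ep$ be the variety of commuting pairs $(x,y)$ with $x\in V^\ep$ and $y$ skew-adjoint of degree $+1$. Let $\Lambda^\ep_\fm$ be its part where $x\in\cO_\fm$.

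\begin{tham}[Theorems \ref{criterion} and \ref{component}]\label{B}
The representation $L(\fm)$ is $\ep$-distinguished if and only if $U$ has an $\ep$-form and the following holds: some $\bK$-equivariant morphism $\C_{V^\ep}\to IC_\fm[j]$ is not a sum of morphisms that factor through $\bG$-equivariant morphisms $IC_\fn[j-k]\to IC_\fm[j]$ with $k>0$.

This is the case whenever $\Lambda^\ep_\fm$ contains a non-empty open subset of $\Lambda^\ep$.
\end{tham}

In particular, $\ep$-distinction depends only on $\fm$, and not on $E/F$ or $\rho$. It also follows that the Zelevinsky involution preserves $\ep$-distinction when $I=\Z$, and reverses the sign $\ep$ when $I=\Z+\frac12$ (Corollary \ref{duality}). We do not know whether the last condition of Theorem \ref{B} is necessary. Nor do we have a purely combinatorial form of the criterion in the cases left open by Theorem \ref{A}(1),(2).

That distinction should be read from the self-dual part of the space of Langlands parameters is the expectation of \cite{Pra,BZSV}. The closest precedent we know for our geometric module is Shtotland's $K$-theoretic description of the Iwahori-invariant functions on $GL_{2n}/Sp_{2n}$ \cite{Sht}. Varieties of self-dual flags such as ours appear in \cite{Eno,VV2}, and we rely on Kato's theory of standard modules \cite{Kat}. The dense orbit condition comes from \cite{GLS} and was studied for $GL_n$ in \cite{LM2}.

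Section 2 turns invariant functionals into vectors in modules over a quiver Hecke algebra, and studies the relations they satisfy. Section 3 constructs such a vector geometrically, and shows by a deformation that it gives the invariant functional on each standard module. Section 4 decides when this functional factors through the Langlands quotient.

\section{Distinction of induced representations}

\subsection{Notations}
Let $\rho$ be a representation of $G_d$ as above. We identify $[a,b]$ with the irreducible quotient of $\nu^a\rho\times\cdots\times\nu^b\rho$. The standard module $\Sigma(\fm)$ is the product of the segments of $\fm$ in order of decreasing $a+b$. From now on $n$ is the sum of the lengths of these segments, and we drop the index from $H$.

Twisting by an extension of $\eta$ to $E^\times$ exchanges the two kinds of distinction and changes $\gamma$. It is therefore enough to study ordinary distinction, and we put $\ep=(-1)^\gamma$. Call $\fm$ \emph{admissible} if it is symmetric and, when $\ep=-1$, its centered segments have even multiplicities.

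We use the geometric lemma in the form of \cite[\S2.1]{Gur} and \cite{Off}. A parabolically induced smooth representation is filtered by the $H$-orbits on the flag variety. Each orbit gives a subdivision of the Levi blocks and an involution of the resulting pieces. Its contribution to the $H$-coinvariants is the space of coinvariants of the corresponding Jacquet module, taken under $H$ on each fixed piece and under $\{(g,g^\tau)\}$ on each pair of pieces. This description is functorial in the inducing data.

An irreducible $\pi\cong\pi^*$ has the form $(\sigma\times\sigma^*)\times\pi_1\times\cdots\times\pi_r$, where the $\pi_j$ lie on distinct $*$-stable lines and $\sigma$ on the other lines. The first factor is distinguished by \cite[Proposition 2.3]{Gur}, a consequence of \cite{BD}. Only the closed orbit contributes to the product. So $\pi$ is distinguished if and only if each $\pi_j$ is, which is the reduction to pure type.

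\begin{lem}\label{std}
The space $\Hom_H(\Sigma(\fm),\C)$ has dimension at most one, and is zero unless $\fm$ is admissible. If $\fm$ is admissible, the product $\Sigma_s$ of the twists $\nu^{(a+b)s}[a,b]$ of its segments, in the same order, is distinguished for every $s\in\C$.
\end{lem}
\begin{proof}
Realize $\Sigma(\fm)$ with the ends of the segments decreasing and with equal segments adjacent. By \cite[Lemma 3.3, Proposition 3.4]{Gur}, an orbit can contribute only if it subdivides no segment, pairs each $\Delta$ with a copy of $\Delta^*$, and fixes only distinguished segments. This forces admissibility. Now group equal segments into irreducible blocks $\Delta\times\cdots\times\Delta$. All contributing orbits lie in a single orbit for this coarser parabolic subgroup. That orbit contributes at most one dimension, by Schur's lemma and the multiplicity one theorem of \cite{Fli}.

For admissible $\fm$, the product of the centered segments is distinguished: either each factor is, or the product has the form $\sigma\times\sigma^*$. The last assertion then follows from \cite[Proposition 2.3]{Gur}.
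\end{proof}

\subsection{Quiver Hecke algebras}
We tacitly replace $I$ by a finite symmetric interval containing all segments in use. Let $P_n=\bigoplus_{\bj\in I^n}\C[z_1,\dots,z_n]e(\bj)$ and $D=\prod_{k\ne l}(z_k-z_l)$. The quiver Hecke algebra $R_n$ \cite{KL,Rou} is the subalgebra of $P_n[D^{-1}]\rtimes S_n$ generated by $P_n$ and the elements $\psi_k$ given by
$$\psi_ke(\bj)=\begin{cases}(z_k-z_{k+1})^{-1}(s_k-1)e(\bj)& j_k=j_{k+1},\\ (z_k-z_{k+1})s_ke(\bj)& j_k=j_{k+1}+1,\\ s_ke(\bj)&\text{otherwise.}\end{cases}$$
It is free over $P_n$ on products $\psi_w$, $w\in S_n$, taken along reduced words. A hat denotes completion at $z=0$, and $R_{[k,l]}$ is the copy of $R_{l-k+1}$ in positions $k,\dots,l$.

Put $\bar\bj=(-j_n,\dots,-j_1)$. The algebra $R_m$ has an anti-automorphism $\iota$ with
$$\iota(e(\bj))=e(\bar\bj),\qquad\iota(z_k)=-z_{m+1-k},\qquad\iota(\psi_k)=\psi_{m-k}.$$
Let $n=2m$. A vector $u$ in an $R_n$-module, with components $u_\bj=e(\bj)u$, is an \emph{$\ep$-vector} if it satisfies the following two conditions.
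\begin{enumerate}
\item[(E1)] $(a\otimes1)u=(1\otimes\iota(a))u$ for all $a\in R_m$. In particular, $u_\bj=0$ unless $\bj=\bar\bj$, and $(z_k+z_{n+1-k})u=0$.
\item[(E2)] For $\bj=\bar\bj$,
$$\begin{array}{ll}\psi_mu_\bj=u_{s_m\bj}&\text{if }j_m\ne0,\ \ep/2,\\ \psi_mu_\bj=2\ep z_mu_{s_m\bj}&\text{if }j_m=\ep/2,\\ \psi_mu_\bj=0&\text{if }j_m=0,\ \ep=-1,\\ z_m\psi_mu_\bj=-u_\bj&\text{if }j_m=0,\ \ep=1.\end{array}$$
\end{enumerate}

We need a uniqueness statement for modules on which the $z_k$ are not nilpotent. Let $\Bbbk\supset\C$ be an algebraically closed field. The generalized eigenspaces of $P_n$ in a finite-dimensional $R_n\otimes\Bbbk$-module are indexed by words in the \emph{letters} $\lambda=(i,c)\in I\times\Bbbk$, and their dimensions form its \emph{character}. Put $\bar\lambda=(-i,-c)$, and extend the bar to words by reversing the order. A \emph{string} is a word $((a,c),(a+1,c),\dots,(b,c))$.

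\begin{lem}\label{unique}
Let $N$ be an irreducible finite-dimensional $R_{2m}\otimes\Bbbk$-module whose character is the shuffle product of a bar-stable multiset of strings. Then the $\ep$-vectors in $N$ form a space of dimension at most one.
\end{lem}
\begin{proof}
On eigenspaces where $z_k-z_{k+1}$ is invertible, replace $\psi_k$ by $s_k$. This makes $N$ a module over the quiver Hecke algebra of a disjoint union of copies of $I$, with idempotents indexed by words in the letters. For an $\ep$-vector $u$, condition (E1) keeps its form. Condition (E2) gives $\psi_me\,u\in P_nu$ for the idempotent $e$ of any word whose $m$-th letter is not $(0,0)$.

Fix a letter $\lambda\neq(0,0)$. Let $e_k$ be the projection to the words beginning with $\lambda^k$, and $Q_k=R_{[1,k]}\otimes R_{[k+1,n]}$. We claim that
\begin{equation}\label{span}e_kR_nu=Q_ke_ku.\end{equation}
We have $R_n=\sum_{l=1}^nQ_1\psi_1\cdots\psi_{l-1}$. By (E1), a factor $\psi_{m+1}\cdots\psi_{l-1}$ acting on $u$ may be replaced by an element of $R_{[1,m]}$. Hence
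$$R_nu=Q_1R_{[1,m+1]}u=\sum_{l\le m+1}Q_1\psi_1\cdots\psi_{l-1}u.$$
After applying $e_1$, the term $l=m+1$ involves only components of $u$ with middle letters $(\bar\lambda,\lambda)$, so (E2) removes $\psi_m$ from it. Thus $e_1R_nu=Q_1e_1R_{[1,m]}u$. For $a\in R_m$, (E1) gives $e_1(a\otimes1)u=(1\otimes\iota(a))e_1u$. This proves \eqref{span} for $k=1$.

The words of $e_ku$ end with $\bar\lambda^k$, and $\bar\lambda\ne\lambda$. So a further $\lambda$ can reach position $k+1$ only from the positions $k+1,\dots,n-k$. As $e_ku$ is an $\ep$-vector for $R_{[k+1,n-k]}$, the case $k=1$ for that algebra gives the inductive step.

Suppose that exactly $r>0$ strings begin with $\lambda$. Then $e_rN\ne0=e_{r+1}N$, and by \eqref{span} the map $u\mapsto e_ru$ is injective on $\ep$-vectors. Apply \cite[\S3.2]{KL} at both ends. It shows that the part of $N$ with words $(\lambda^r,\dots,\bar\lambda^r)$ is an outer tensor product $A\boxtimes N'\boxtimes A'$ of irreducible modules, with $A,A'$ over nil-Hecke algebras of rank $r$. The character of $N'$ is the shuffle product of the strings with initial letters $\lambda$ and final letters $\bar\lambda$ removed. By Schur's lemma, (E1) confines the factor of $e_ru$ in $A\boxtimes A'$ to a line. Its factor in $N'$ is an $\ep$-vector, so induction applies.

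In the remaining case all strings begin with $(0,0)$, and by symmetry they all equal $((0,0))$. Then $N$ is the coinvariant algebra of $S_n$, with $s_k=1+(z_k-z_{k+1})\psi_k$ acting by permutation. The conditions give $s_ks_{n-k}u=-u$ for $k<m$ and $s_mu=-\ep u$. So $u$ transforms by a fixed character of the hyperoctahedral group
$$\mathsf B=\langle w_1,\dots,w_m\rangle,\qquad w_k=s_ks_{n-k}\ (k<m),\qquad w_m=s_m.$$
It is also killed by all $z_k+z_{n+1-k}$. Up to the sign character, the annihilator of these elements is dual to the quotient of $N$ by them. That quotient is the coinvariant algebra of $\mathsf B$, hence the regular representation, in which each character occurs once.
\end{proof}

\subsection{Consequences of the geometric lemma}
Let $G_d^1$ be the kernel of $\nu$. Let $\Pi_1$ be compactly induced to $G_d$ from an irreducible constituent of $\rho|_{G_d^1}$, and $\Pi_n=\Pi_1\times\cdots\times\Pi_1$. Then $\End\Pi_1=\C[X^{\pm1}]$, where $X$ specializes to $\bq^s$ at $\nu^s\rho$, for some $\bq>1$. We use three standard facts.
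\begin{itemize}
\item $\Pi_n$ is a progenerator of its Bernstein block. The algebra $\cH_n=\End\Pi_n$ is the affine Hecke algebra of $GL_n$ with parameter $\bq$, and parabolic induction gives its parabolic subalgebras \cite{Hei,Roc}.
\item The completion of $\cH_n$ at the central characters supported on $I$ is $\hat R_n$, with $X_ke(\bj)=\bq^{j_k}e^{z_k}e(\bj)$, compatibly with parabolic subalgebras \cite{BK,Rou,Web}.
\item Let $\Pi_M=\bigotimes\Pi_{n_j}$ and $\cH_M=\bigotimes\cH_{n_j}$ correspond to a Levi subgroup $M$. By Bernstein's second adjunction, the Jacquet module along the opposite parabolic subgroup is
\begin{equation}\label{adj}\bar r_M\Pi_n=\cH_n\otimes_{\cH_M}\Pi_M,\end{equation}
and $1\otimes\Pi_M$ is the part coming from the open Bruhat cell.
\end{itemize}

For $\sigma$ of finite length in the block, put $\bN(\sigma)=\Hom(\Pi_n,\sigma)^*$. This is a contravariant equivalence with finite-dimensional left $\cH_n$-modules. The module of $[a,b]$ has the single word $(a,\dots,b)$, products correspond to shuffles of characters, and $*$ corresponds to the bar. Let $\cM_n=(\Pi_n)_H$ be the module of coinvariants. Then
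\begin{equation}\label{hom}\Hom_H(\sigma,\C)=\Hom_{\cH_n}(\cM_n,\bN(\sigma)).\end{equation}

A uniformizer of $F$, as a central element, acts on $\Pi_1$ by a non-constant monomial in $X$ and on $\cM_1$ trivially. So $\cM_1$ is semisimple and finite-dimensional. Its completion $\hat\cM_1$ is the one-dimensional module at $0$ if $0\in I$ and $\ep=1$, and is zero otherwise.

Put $\cB_k=(\Pi_k\otimes\Pi_k^\tau)_{G_{kd}}$. Restriction to $G_d^1$ shows that $\cB_1$ is free of rank one over $\C[X_1^{\pm1}]$, with $X_1X_2$ acting as $1$. Fix a generator $b$. By the geometric lemma, $\cM_n$ is finitely generated over $\C[X_1^{\pm1},\dots,X_n^{\pm1}]$.

The open orbit for the Levi subgroup $G_{kd}\times G_{(n-2k)d}\times G_{kd}$ gives a map
$$c_k:\cB_k\otimes\cM_{n-2k}\to\cM_n,$$
linear over $\cH_k\otimes\cH_{n-2k}\otimes\cH_k$. For $n=2m$, let $v=v_n\in\cM_n$ be the image of $b^{\otimes m}$ under the map given by the open orbit for $G_d^n$. This orbit lies in the open orbit of every larger parabolic subgroup. Hence $v_n=c_k(b_k\otimes v_{n-2k})$, where $b_k\in\cB_k$ is the image of $b^{\otimes k}$ from the open Bruhat cell. Note that $X_kX_{n+1-k}v=v$.

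\begin{lem}\label{vee}
Let $n=2m$.
\begin{enumerate}
\item $\cB_m$ is free on $b_m$ over each of the two copies of $\cH_m$.
\item No non-zero Laurent polynomial in $X_1,\dots,X_m$ kills $v$.
\item $v$ generates $\hat\cM_n$ over $\hat R_n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Frobenius reciprocity, $\cB_m$ is the space of $G_d^m$-coinvariants of the tensor product of $\Pi_1^{\otimes m}$ with the Jacquet module of $\Pi_m^\tau$. By \eqref{adj} this is $\cH_m\otimes_{\cH_1^{\otimes m}}\cB_1^{\otimes m}=\cH_mb_m$. The other side is symmetric.

(2) The product $\nu^{t_1}\rho\times\cdots\times\nu^{t_m}\rho\times\nu^{-t_m}\rho\times\cdots\times\nu^{-t_1}\rho$ is distinguished. For generic $(t_k)$ only the open orbit contributes, so the functional is non-zero on the image of $v$. A polynomial that kills $v$ therefore vanishes at generic points.

(3) By induction and Nakayama's lemma, it suffices to show that no surjection $\ell:\cM_n\to N$, onto a simple module supported on $I$, kills the image of $c_1$. Suppose that one does.

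By cuspidality, only the open and the closed orbit contribute for $\Pi_1\times\Pi_{n-1}$. By \eqref{adj}, the contribution of the open one is generated over $\cH_{n-1}$ by the image of $c_1$. So $N$ is a quotient of $\cM_1\otimes\cM_{n-1}$ over $\cH_1\otimes\cH_{n-1}$. Thus all words of $N$ begin with $0$, and $z_1=0$ on $N$. No word begins with $(0,0)$, since $z_1$ is non-zero on every non-zero module over the nil-Hecke algebra of rank two.

Let $N'$ be a simple quotient of $N$ over $\cH_{n-1}$. Both $N$ and $N'$ correspond to distinguished representations, so their sets of words are bar-stable by \cite{Fli}. No word of $N'$ begins with $0$, hence none ends with $0$. By Frobenius reciprocity, each word of $N$ is a shuffle of $(0)$ with a word of $N'$. As $n\ge2$, such a shuffle cannot both begin and end with $0$. But every word of $N$ does, a contradiction.
\end{proof}

\begin{lem}\label{rankone}
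The module $\hat\cM_2$ is torsion-free over $\C[[z_1]]$, and $v_2$ is an $\ep$-vector multiplied by a unit of $\hat P_2$.
\end{lem}
\begin{proof}
Write $z=z_1$, and let $v^i$ be the component of $v_2$ in the word $(i,-i)$. Each $\C[[z]]v^i$ is free by Lemma \ref{vee}(2), and the quotient of $\hat\cM_2$ by their sum is $\hat\cM_1\otimes\hat\cM_1$.

For $i\ne0$ we therefore have $\psi_1v^i=f_iv^{-i}$ with $f_i\in\C[[z]]$. If $i\neq\pm\frac12$, then $\psi_1^2=1$, and we can rescale so that $f_i=f_{-i}=1$. On $v^{1/2}$ we have $\psi_1^2=-2z$, so exactly one of $f_{\pm1/2}$ is a unit. The module of the segment $[-\frac12,\frac12]$ is a quotient of $\hat\cM_2$ exactly when $f_{1/2}$ is not a unit, and by \eqref{hom} this happens exactly when $\ep=1$. Rescaling the unit to $1$ gives (E2).

Let $M$ be the part of $\hat\cM_2$ with word $(0,0)$. The submodule $\C[[z]]v^0$ has codimension $\delta=(1+\ep)/2\le1$ in $M$. A non-zero nil-Hecke module has dimension at least two, so $M$ has no non-zero finite-dimensional submodule. It follows that the central element $z_1+z_2$ kills $M$, and that $M$ is free of rank one over $\C[[z]]$. The semilinear involution $s_1=1+2z\psi_1$ is trivial modulo $z$. By averaging, it fixes a generator $v'$, and then $\psi_1v'=0$. Finally $v^0$ is a unit multiple of $z^\delta v'$, which satisfies (E2).
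\end{proof}

\section{Distinction of standard modules}

\subsection{Self-adjoint quiver representations}
Let $U,V,\bG$ be as in the introduction. The orbit $\cO_\fm$ consists of the $x$ with one Jordan block in degrees $a,\dots,b$ for each $[a,b]\in\fm$. Write $\fm\le\fn$ when $\cO_\fm\subset\overline{\cO_\fn}$.

For a word $\bj$, let $\tilde V_\bj$ be the smooth variety of pairs $(x,W_\bullet)$, where $W_\bullet$ is a complete graded flag in $U$ with $W_k/W_{k-1}$ of degree $j_k$ and $xW_k\subset W_{k-1}$. Let $p_\bj:\tilde V_\bj\to V$ be the projection, $\cF_\bj(x)$ its fiber, and $\cF(x)=\bigsqcup_\bj\cF_\bj(x)$. Put $\cL=\bigoplus_\bj p_{\bj*}\C$.

By \cite{VV}, the block $R$ of $R_n$ attached to $U$ is $\Ext^*_\bG(\cL,\cL)$. Here $z_k=c_1(W_k/W_{k-1})$. The element $\psi_k$ acts by pull-push along a $\mathbb P^1$-bundle, by push-forward from a divisor, by Gysin restriction to a divisor, or by an identification. In each case the operation is determined by the action of $x$ on $W_{k+1}/W_{k-1}$.

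We recall the following from \cite[Chapter 8]{CG} and \cite[\S1]{Kat}. We have $\cL=\bigoplus_\fn IC_\fn\otimes N_\fn$, where the $N_\fn$ are the simple graded $R$-modules. For $x\in\cO_\fm$, the variety $\cF(x)$ has no odd cohomology, and $H_*^{\bG_x}(\cF(x))$ is a quotient of the projective cover of $N_\fm$. Dually, the stalk
$$\nabla_\fm=H^*(\cF(x))=\bigoplus_{\fn\ge\fm}H^*(IC_\fn)_x\otimes N_\fn$$
has simple socle $N_\fm$, the summand $\fn=\fm$. Its character is the shuffle product of the segments of $\fm$.

By unitriangularity, $N_\fm=\bN(L(\fm))$. Moreover $\nabla_\fm\cong\bN(\Sigma(\fm))$. Indeed, $\nabla_\fm=\bN(\sigma)$ for a representation $\sigma$ with the composition factors of $\Sigma(\fm)$ and with $L(\fm)$ as its only irreducible quotient. The Langlands datum is a direct summand of the Jacquet module of $\sigma$, so $\Sigma(\fm)\to L(\fm)$ lifts to $\sigma$. The lift is onto, hence bijective.

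Fix an $\ep$-form on $U$. By the classification of self-dual quiver representations \cite{DW}, the set $\cO^\ep_\fm=\cO_\fm\cap V^\ep$ is non-empty exactly for admissible $\fm$, and is then a single $\bK$-orbit. For $x$ in it, the Jordan blocks can be chosen so that the form pairs the sum $U^c$ of the blocks with $a+b=c$ with $U^{-c}$. The reductive part of $\bG_x$ is a product of general linear groups. That of $\bK_x$ has a diagonally embedded general linear group for each pair of non-centered segments, and an orthogonal or symplectic group for each centered one. Hence $H^*_{\bG_x}\to H^*_{\bK_x}$ is onto, our coefficients being $\C$.

Let $i:V^\ep\to V$ be the inclusion. Using equivariant Borel--Moore homology, we define the $R$-module
$$\cG=\Ext^*_\bK(\C_{V^\ep},\cL)=H^*_\bK(V^\ep,i^!\cL)=\bigoplus_\bj H_*^\bK(p_\bj^{-1}V^\ep).$$
Let $x\in\cO_\fm^\ep$. The submanifolds $V^\ep$ and $\cO_\fm$ meet cleanly, since the adjoint is an involution of $V$ that preserves $\cO_\fm$ and has fixed space $V^\ep$. Let $e$ be the codimension of $\cO_\fm^\ep$ in $\cO_\fm$. A $\bG$-equivariant complex $\mathcal E$ is locally constant on $\cO_\fm$. So restriction to $\cO_\fm$, followed by the Thom isomorphism, gives a map, natural in $\mathcal E$,
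$$\res_x:H^*_\bK(V^\ep,i^!\mathcal E)\to H^{*-2e}_{\bK_x}(\mathcal E_x)\to H^{*-2e}(\mathcal E_x).$$
In particular, we get a homomorphism $\res_x:\cG\to\nabla_\fm$.

\begin{lem}\label{layers}
\begin{enumerate}
\item The orbits filter $\cG$, with one subquotient $\cG_\fn$ for each admissible $\fn$, and $N_\fn$ is the only simple graded quotient of $\cG_\fn$. For each $\bG$-stable open $\Omega\subset V$, restriction from $V^\ep$ to $V^\ep\cap\Omega$ is surjective on $\cG$.
\item $\Hom_R(\cG,\nabla_\fm)$ is zero if $\fm$ is not admissible, and is otherwise spanned by $\res_x\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
For $x'\in\cO_\fn^\ep$, the homology over $\cO_\fn^\ep$ is
$$\cG_\fn=H_*^{\bK_{x'}}(\cF(x'))=H^*_{\bK_{x'}}\otimes_{H^*_{\bG_{x'}}}H_*^{\bG_{x'}}(\cF(x')).$$
It lies in even degrees, so all long exact sequences of the stratification break into short ones. It is a quotient of $H_*^{\bG_{x'}}(\cF(x'))$, hence of the projective cover of $N_\fn$. This proves (1).

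The composition factors of $\cG_\fn$ have parameters $\ge\fn$. The image of a non-zero map $\cG_\fn\to\nabla_\fm$ has quotient $N_\fn$ and socle $N_\fm$, so $\fn\ge\fm\ge\fn$. For $\fn=\fm$ there is at most a line of such maps, since $N_\fm$ occurs once in $\nabla_\fm$. Finally, take $\Omega$ in which $\cO_\fm$ is closed. On $\Omega$ the sheaf $IC_\fm$ is constant on $\cO_\fm$, and $\res_x$ is non-zero on its Thom class. By (1), this class extends to $V^\ep$.
\end{proof}

\subsection{A generator}
In the rest of this section $n=2m$. For $\bj=\bar\bj$, let $Y_\bj\subset p_\bj^{-1}V^\ep$ be defined by $W_k^\perp=W_{n-k}$ for all $k$. It is a vector bundle over the quotient of $\bK$ by a Borel subgroup of its identity component. Put $\omega=\sum_\bj[Y_\bj]\in\cG$.

\begin{lem}\label{omega}
\begin{enumerate}
\item $\omega$ is an $\ep$-vector.
\item No non-zero polynomial in $z_1,\dots,z_m$ kills a class $[Y_\bj]$.
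\item $\omega$ generates $\cG$, and $\res_x\omega\ne0$ for every $x\in V^\ep$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The operators $\psi_k$ commute with smooth pull-back and proper push-forward. Consider the stack of pairs $(x,W_m)$, with $x\in V^\ep$ and $W_m$ a stable graded Lagrangian. It is smooth over the stack of quiver representations $(W_m,x|_{W_m})$. A stable flag through $W_m$ amounts to the two stable flags $(W_k)$ and $(W_{n-k}^\perp)$ in $W_m$. The homology of the stack of such pairs of flags is $R_m$, with the diagonal as unit. Pull-back followed by push-forward thus gives a map $R_m\to\cG$ with $1\mapsto\omega$. It turns left multiplication by $a$ into $a\otimes1$, and right multiplication into $1\otimes\iota(a)$. This is (E1).

Similarly, the stack of $x\in V^\ep$ with a stable isotropic flag $W_1\subset\dots\subset W_{m-1}$ is smooth over the stack of self-adjoint representations on the plane $W_{m-1}^\perp/W_{m-1}$. This reduces (E2) to $n=2$, where there are three cases.

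If $j_1\ne0,\pm\frac12$, then $\psi_1$ is an identification. If $j_1=\pm\frac12$, then $\tilde V_{(-1/2,1/2)}=V$ is a line, and $\tilde V_{(1/2,-1/2)}$ is its origin. The Euler class of $V$ is $2z_1$ in the first word and $-2z_1$ in the second. Since $V^{+1}=V$ and $V^{-1}=0$, we get (E2). If $j_1=0$, then $\tilde V_\bj=\mathbb P^1$. For $\ep=-1$ we have $\omega=[\mathbb P^1]$ and $\psi_1\omega=0$. For $\ep=1$, $\omega$ is the class $-2z_1[\mathbb P^1]$ of the two isotropic lines, and $\psi_1\omega=2[\mathbb P^1]$.

(2) Push forward to $\tilde V_\bj$ and restrict back to $Y_\bj$. On the domain $H^*_\bK(Y_\bj)=\C[z_1,\dots,z_m]$, this is multiplication by the Euler class of the normal bundle. That class is a product of non-zero forms $z_k-z_l$, where $z_{n+1-k}=-z_k$.

(3) Let $x\in\cO_\fm^\ep$. Let $\bj^c$ list the degrees of $U^c$ in increasing order, and let $\bj$ be the concatenation of the $\bj^c$ in order of decreasing $c$. Then $\bj=\bar\bj$. A block $[a',b']$ has a non-split extension with submodule $[a,b]$ only if $a+b<a'+b'$. So each $x|_{U^c}$ has an open orbit, and every successive extension of these representations in the given order splits. Therefore the image of $p_\bj$ is $\overline{\cO_\fm}$.

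The fiber $Y_{\bj,x}$ of $Y_\bj$ over $x$ is non-empty. To see this, run through the $U^c$ with $c>0$, then through the negative degrees of $U^0$, and then through a maximal isotropic flag in the degree zero part of $U^0$, which has even dimension. The class of the projective variety $Y_{\bj,x}$ in $H_*(\cF_\bj(x))$ is non-zero.

Near $x$, the complex $p_{\bj*}\C$ is a sum of shifts of $IC_\fm$. Hence $\res_x[Y_\bj]\ne0$, and $[Y_\bj]$ has non-zero image in the quotient $N_\fm$ of $\cG_\fm$. So $[Y_\bj]$, which is supported over $\overline{\cO_\fm}$, generates $\cG_\fm$. This holds for every admissible $\fm$, and (3) follows from Lemma \ref{layers}.
\end{proof}

\subsection{The invariant functional}
On the vectors $v$ and $\omega$, the algebra $\hat P_n$ acts through its quotient $\cA\cong\hat P_m$ in which $\bj=\bar\bj$ and $z_{n+1-k}=-z_k$. The group $\mathsf B$ acts on $\cA$.

\begin{prop}\label{normal}
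There is $f\in\cA^\times$ such that $fv\in\hat\cM_n$ is an $\ep$-vector.
\end{prop}
\begin{proof}
We have $\hat R_n[D^{-1}]=\hat P_n[D^{-1}]\rtimes S_n$. After inverting $D$, conditions (E1) and (E2) for a vector $u$ give equations $w_ku=g_ku$, with $g_k\in\cA[D^{-1}]^\times$ independent of $u$. By Lemma \ref{omega}(1),(2), the $g_k$ extend to a $1$-cocycle of $\mathsf B$. We claim that
\begin{equation}\label{cocycle}w_kv=h_kg_kv,\qquad h_k\in\cA^\times,\end{equation}
and that $h_k$ has constant term $1$ at each word fixed by $w_k$.

For $k=m$ this follows from Lemma \ref{rankone} by applying $c_{m-1}$. Let $k<m$. By Lemma \ref{vee}(1) there is an automorphism $\phi$ of $\hat R_m$ with
$$(a\otimes1)b_m=(1\otimes\iota(\phi(a)))b_m.$$
It is the identity on $\hat P_m$. As $\hat P_m[D^{-1}]$ is its own centralizer, $\phi(s_k)=h_ks_k$ for some $h_k\in\hat P_m[D^{-1}]^\times$. By the basis theorem, $\hat R_m\cap\hat P_m[D^{-1}]s_k$ is a free $\hat P_m$-module of rank one. It is stable under $\phi^{\pm1}$, so $h_k\in\hat P_m^\times$. At a word with $j_k=j_{k+1}$, the element $\phi(\psi_k)=(z_k-z_{k+1})^{-1}(h_ks_k-1)$ lies in $\hat R_m$, which forces $h_k\equiv1$ modulo $z_k-z_{k+1}$. The displayed relation for $a=s_k$, together with $h_ks_k(h_k)=1$, now gives \eqref{cocycle}.

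By Lemma \ref{vee}(2), $\cA v$ is free over $\cA$. So the $h_k$ extend to a $1$-cocycle of $\mathsf B$ with values in $\cA^\times$. In each $\mathsf B$-orbit of words choose the one with $j_1\ge\dots\ge j_m\ge0$. Its stabilizer $\mathsf B_\bj$ is generated by some of the $w_k$. Power series with constant term $1$ form a uniquely divisible group. By Shapiro's lemma, the class of the cocycle is therefore given by the characters of the groups $\mathsf B_\bj$ that are read from constant terms. These characters are trivial. So after multiplying $v$ by a unit we have $h_k=1$ for all $k$.

For the rescaled vector, $\phi$ is the identity, which is (E1). Condition (E2) holds in the completion of $\cB_1^{\otimes(m-1)}\otimes\cM_2$, since it holds there after inverting $D$ and this module is torsion-free by Lemma \ref{rankone}. Hence it holds in $\hat\cM_n$.
\end{proof}

We replace $v$ by $fv$, which still generates $\hat\cM_n$.

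\begin{thm}\label{compare}
Let $\fm$ be admissible, $n$ even and $x\in\cO^\ep_\fm$. The line $\Hom_H(\Sigma(\fm),\C)=\Hom(\cM_n,\nabla_\fm)$ is spanned by a map that sends $v$ to $\res_x\omega$. The image of this map is $\res_x(\cG)$.
\end{thm}
\begin{proof}
Let $T=\C^\times$ act on $U^c$ with weight $c$, so that $T\subset\bK_x$. Put
$$\nabla^T=H_T^*(\cF(x))\otimes_{\C[t]}\C[[t]].$$
This is free over $\C[[t]]$, with reduction $\nabla_\fm$. The $z_k$ are nilpotent modulo $t$, so $\hat R_n$ and $\cH_n$ act on it. The algebras $R_n$, $\hat R_n$ and $\cH_n$ generate the same $\C[[t]]$-algebra of endomorphisms. The $T$-equivariant version of $\res_x$ takes $\omega$ to an $\ep$-vector $u\in\nabla^T$ that lifts $\res_x\omega\neq0$.

Let $N=\nabla^T[t^{-1}]$. The $T$-fixed flags in $\cF(x)$ are the shuffles of stable flags in the spaces $U^c$. By the localization theorem, the character of $N$ is the shuffle product of the strings $((a,ct),\dots,(b,ct))$, where $[a,b]\in\fm$ and $c=a+b$.

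Now consider the representations $\Sigma_s$ of Lemma \ref{std}. The modules $\bN(\Sigma_s)$ form an algebraic family in the variable $\bq^s$. For generic $s$ they are irreducible, because no two of the twisted segments are linked. They all receive a non-zero map from the finitely presented module $\cM_n$. Both properties pass to the generic point of the family, and so to its point $\bq^s=e^t$ over $\C((t))$. The module at this point has the same character as $N$. Characters of irreducible modules are linearly independent, so the two modules are isomorphic.

Thus $N$ is absolutely irreducible, and there is a non-zero map $\ell:\cM_n\to N$. Its image is bounded, so it extends to $\hat\cM_n$. As $v$ generates, $\ell(v)$ is a non-zero $\ep$-vector. By Lemma \ref{unique} we can scale $\ell$ so that $\ell(v)=u$. Then $\ell(\hat\cM_n)=\hat R_nu\subset\nabla^T$.

Reduction modulo $t$ gives a map $\cM_n\to\nabla_\fm$ that sends $v$ to $\res_x\omega\ne0$. It spans the space of all such maps by Lemma \ref{std}. Its image is $R\cdot\res_x\omega$, which is $\res_x(\cG)$ by Lemma \ref{omega}(3).
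\end{proof}

\section{Distinction of irreducible representations}

\subsection{The criterion}
If $U$ has no $\ep$-form, then $\fm$ is not admissible and $L(\fm)$ is not $\ep$-distinguished. So we assume that it has one. The number $n$ may now be odd.

\begin{thm}\label{criterion}
The following are equivalent.
\begin{enumerate}
\item $L(\fm)$ is $\ep$-distinguished.
\item $N_\fm$ is a quotient of $\cG$.
\item $\fm$ is admissible and, for $x\in\cO_\fm^\ep$, the map $\res_x$ vanishes on $H^*_\bK(V^\ep,i^!IC_\fn)$ for every $\fn\ne\fm$.
\end{enumerate}
\end{thm}
The algebra $\Ext_\bG^*(\bigoplus IC_\fn,\bigoplus IC_\fn)$ is Morita equivalent to $R$, and its graded radical is its part of positive degree. So (2) is the condition stated in Theorem \ref{B}.

\begin{proof}
Each condition implies admissibility, by Lemmas \ref{std} and \ref{layers}. Condition (3) says that $\res_x(\cG)$ is the socle $N_\fm$ of $\nabla_\fm$. It is equivalent to (2) by Lemma \ref{layers}(2). For even $n$, it is equivalent to (1) by Theorem \ref{compare} and \eqref{hom}.

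By Lemma \ref{layers}(1), condition (3) can be tested on any $\bG$-stable open $\Omega$ containing $x$. There it depends only on the morphism of stacks $[(V^\ep\cap\Omega)/\bK]\to[\Omega/\bG]$. We call this \emph{locality}.

Let $n$ be odd, so that $I=\Z$ and $\ep=1$. Choose $\Delta=[-r,r]$ with all segments of $\fm$ inside $[-r+1,r-1]$, and put $\fm'=\fm+\Delta$. The total length of $\fm'$ is even, and $L(\fm')=\Delta\times L(\fm)$ by \cite[Proposition 8.5]{Zel}. Only the closed orbit contributes to this product, since any other orbit pairs a piece of $\Delta$ containing $\nu^{-r}\rho$ with a piece of $L(\fm)$. As $\Delta$ is distinguished, (1) holds for $\fm$ if and only if it holds for $\fm'$.

On the geometric side, take for $\fm'$ the open set where $x^{2r}\ne0$. There the block $\Delta$ splits off canonically, and orthogonally when $x$ is self-adjoint. The two stacks are thus $[V^\ep/(\bK\times\{\pm1\})]$ and $[V/(\bG\times\C^\times)]$, with the extra factors acting trivially. By locality, (3) holds for $\fm$ if and only if it holds for $\fm'$.
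\end{proof}

\begin{cor}\label{duality}
Let $\fm$ be symmetric.
\begin{enumerate}
\item $L(\fm)$ is $\ep$-distinguished if and only if $L(\tilde\fm)$ is.
\item Put $\ep'=\ep$ if $I=\Z$, and $\ep'=-\ep$ if $I=\Z+\frac12$. Then $L(\fm)$ is $\ep$-distinguished if and only if $L(\fm^t)$ is $\ep'$-distinguished.
\end{enumerate}
\end{cor}
\begin{proof}
(1) We may assume that $I=\Z$ and that $\fm$, equivalently $\tilde\fm$, is admissible. For $\tilde\fm$, take the open set where the arrow from degree $\frac12$ to degree $-\frac12$ is invertible. Identifying its source and target recovers $[V/\bG]$. An invertible self-adjoint arrow is the same as a non-degenerate $\ep$-symmetric form on $U_0$, so the self-adjoint locus becomes $[V^\ep/\bK]$. Now apply locality.

(2) The dual space $V^*$ consists of the endomorphisms of degree $+1$, and the annihilator of $V^\ep$ consists of the skew-adjoint ones. All our sheaves are monodromic, since a one-parameter subgroup of $\bK$ scales $V$. The Fourier--Sato transform is an equivalence of the equivariant categories. It takes $\C_{V^\ep}$ to a shift of the constant sheaf on the annihilator, and $IC_\fm$ to the simple perverse sheaf on $V^*$ with parameter $\fm^t$ \cite{EM}.

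Multiply the form on $U_i\times U_{-i}$ by a sign that alternates with $i$. This gives an $\ep'$-form with the same isometry group, for which the annihilator consists of the self-adjoint elements. Reversing the grading identifies $V^*$ with $V$ and fixes the symmetric multisegment $\fm^t$. So the condition of Theorem \ref{B} for $(\fm,\ep)$ becomes the same condition for $(\fm^t,\ep')$.
\end{proof}

\subsection{Components of the commuting variety}
Let $\Lambda\subset V\times V^*$ be the variety of commuting pairs. It is the disjoint union of the conormal bundles $\Lambda_\fn$ of the orbits, all of dimension $\dim V$. Then $\Lambda^\ep=\Lambda\cap T^*_{V^\ep}V$, and $\Lambda^\ep_\fm$ is a vector bundle over $\cO^\ep_\fm$.

\begin{thm}\label{component}
If $\Lambda^\ep_\fm$ contains a non-empty open subset of $\Lambda^\ep$, then $L(\fm)$ is $\ep$-distinguished.
\end{thm}
\begin{proof}
Let $\mu$ be the functor of microlocalization along $V^\ep$, with values in complexes on $T^*_{V^\ep}V$. We use three of its properties from \cite{KS}. The direct image of $\mu\mathcal E$ to $V^\ep$ is $i^!\mathcal E$ (\S4.3). The support of $\mu\mathcal E$ lies in the microsupport of $\mathcal E$ (\S5.4). Up to a fixed shift, $\mu$ preserves perversity (\S10.3).

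Thus the $\mu IC_\fn$ are perverse sheaves supported on $\Lambda^\ep$, all with the same shift. Choose a general point $p=(x,y)$ of the given open subset. Near $p$ they are all local systems on a smooth variety. So their stalks at $p$ lie in a single degree, which does not depend on $\fn$.

Suppose that $\res_x\phi\ne0$ for a class $\phi\in H^*_\bK(V^\ep,i^!IC_\fn)$ with $\fn\neq\fm$. Forget equivariance, and work in a small neighborhood of $x$ that meets $\cO_\fm$ and $\cO_\fm^\ep$ in closed contractible sets. There $IC_\fn|_{\cO_\fm}$ is a constant complex, lying in degrees $<-\dim\cO_\fm$. A linear form on its stalk that does not kill $\res_x\phi$ therefore gives a local morphism
$$\xi:IC_\fn\to IC_\fm[k],\qquad k>0,$$
with $\res_x(\xi\phi)\ne0$. So $\xi\phi$ is a non-zero multiple of the Thom class of $\cO_\fm^\ep$ in $\cO_\fm$.

Since $V^\ep$ and $\cO_\fm$ meet cleanly, $\mu IC_\fm$ is a shifted constant sheaf on the bundle $\Lambda_\fm^\ep$ over this neighborhood. The Thom class corresponds to a nowhere vanishing section of it. Hence the germ of $\xi\phi$ at $p$ is non-zero. But this germ is the image of the germ of $\phi$ under the map $(\mu IC_\fn)_p\to(\mu IC_\fm)_p[k]$, which is zero for degree reasons. This contradiction proves condition (3) of Theorem \ref{criterion}.
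\end{proof}

\subsection{Jacquet's conjecture}
\begin{thm}\label{centered}
Let $\fm$ be symmetric. If $\fm$ has no centered segment, then $L(\fm)$ is $(-1)$-distinguished, and if some centered segment has odd multiplicity in $\fm$, then it is not. The same holds for $(+1)$-distinction of $L(\fm)$, with the conditions imposed on $\fm^\sharp$.
\end{thm}
\begin{proof}
By Corollary \ref{duality}, $L(\fm)$ is $(+1)$-distinguished if and only if $L(\fm^\sharp)$ is $(-1)$-distinguished. So it is enough to treat $\ep=-1$. The negative assertion is in Lemma \ref{std}.

We compute $\dim\Lambda^\ep_\fn$ for admissible $\fn$. Let $\dagger$ denote the adjoint, $\mathfrak g=\operatorname{Lie}\bG$, and $x\in\cO_\fn^\ep$. The tangent space of $\cO_\fn^\ep$ at $x$ is the self-adjoint part of $[\mathfrak g,x]$. The fiber of $\Lambda^\ep_\fn$ is the annihilator of $V^\ep+[\mathfrak g,x]$. Since $[g,x]^\dagger=-[g^\dagger,x]$, we get, with constants independent of $\fn$,
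$$\dim\Lambda^\ep_\fn=\mathrm{const}+\tr(\dagger\,|\,[\mathfrak g,x])=\mathrm{const}'+\tr(\dagger\,|\,\mathfrak g_x).$$

The centralizer $\mathfrak g_x$ is identified with the space of degree zero bilinear forms for which $x$ is self-adjoint, and $\dagger$ becomes $\ep$ times transposition. Only forms on a single Jordan block contribute to the trace. The block $[a,b]$ carries a non-zero such form exactly when $0\le b\le-a$, and this form is symmetric and unique up to a scalar. Let $c(\fn)$ be the number of centered segments, and $r(\fn)$ the number of segments with $a\le0\le b$. By the symmetry of $\fn$,
$$\dim\Lambda^\ep_\fn=\mathrm{const}'+\ep\,\frac{r(\fn)+c(\fn)}2.$$

Now let $\ep=-1$ and $c(\fm)=0$, so that $\fm$ is admissible. If $\Lambda_\fm^\ep$ contained no non-empty open subset of $\Lambda^\ep$, it would lie in the closure of some $\Lambda_\fn^\ep$ of larger dimension, with $\fn>\fm$. But $r(\fn)$ is either $\dim U_0$ or the rank of $x:U_{1/2}\to U_{-1/2}$, so $r(\fn)\ge r(\fm)$. Also $c(\fn)\ge0=c(\fm)$. This contradicts the dimension formula, so Theorem \ref{component} applies.
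\end{proof}

\begin{rem}
Let $\fm$ be a symmetric ladder with $l$ segments and $k$ proper components. Then $\tilde\fm$ is such a ladder too. It is given by the rows of a skew diagram with $k$ connected components, and $\fm^\sharp$ is the ladder given by the columns \cite[\S3]{LM}. The number $l'$ of columns satisfies $l+l'=k+q$, where $q$ is the number of points covered by $\tilde\fm$, an even number. A symmetric ladder has one centered segment if its number of segments is odd, and none otherwise.

If $k$ is even, then $l$ and $l'$ are even, and $L(\fm)$ has both kinds of distinction. If $k$ is odd, exactly one of $l,l'$ is even, so $L(\fm)$ is $\eta^{\gamma+l+1}$-distinguished and not $\eta^{\gamma+l}$-distinguished. These are Theorems 4.3 and 4.6 of \cite{Gur}.
\end{rem}

\begin{rem}
For $\fm=[1,2]+[-1,1]+[0,0]+[-2,-1]$, the representation $\pi=L(\fm)$ is Leclerc's example in which $\pi\times\pi$ is reducible \cite{Lec,LM2}. Here
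$$\fm^\sharp=[\tfrac32,\tfrac52]+[\tfrac12,\tfrac32]+[\tfrac12,\tfrac12]+[-\tfrac12,-\tfrac12]+[-\tfrac32,-\tfrac12]+[-\tfrac52,-\tfrac32].$$
So $\pi$ is $\eta^\gamma$-distinguished and not $\eta^{\gamma+1}$-distinguished.
\end{rem}

A point $(x,y)\in\Lambda$ makes $U$ a module over the preprojective algebra. The modules whose orbit is open are the rigid ones.

\begin{thm}\label{rigid}
Let $\fm$ be symmetric, and suppose that $\Lambda_\fm$ has a dense $\bG$-orbit, with module $M=(U,x,y)$. If $U$ has an $\ep$-form for which $x$ is self-adjoint and $y$ is skew-adjoint, then $L(\fm)$ is $\ep$-distinguished. If $M$ is indecomposable, such a form exists for some $\ep$.
\end{thm}
\begin{proof}
The dense orbit meets the closure of no other $\Lambda_\fn$, since all the $\Lambda_\fn$ have the same dimension. So it is open in $\Lambda$. Under the first hypothesis it meets $\Lambda^\ep$, and Theorem \ref{component} applies.

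The operation $(U,x,y)\mapsto(U^*,{}^tx,-{}^ty)$ preserves $\Lambda_\fm$, as $\fm$ is symmetric, and hence preserves its dense orbit. So there is a non-degenerate bilinear form $B$ of degree zero on $U$ for which $x$ is self-adjoint and $y$ is skew-adjoint. Its symmetric and alternating parts $B_\pm$ have the same adjointness properties. The elements $B^{-1}B_\pm$ of $\End M$ add up to $1$. If $M$ is indecomposable, this ring is local, so one of $B_\pm$ is non-degenerate.
\end{proof}

\end{document}
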